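\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Deciding the existence of perfect powers]{Deciding whether an elliptic divisibility sequence contains a perfect power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(B_n)_{n\ge1}$ be the elliptic divisibility sequence of a non-torsion point $P$ on an elliptic curve $E/\Q$. Nowroozi and Siksek proved, ineffectively, that it contains finitely many perfect powers if $P$ is non-integral and two conditions hold at the real place. For every non-integral $P$, we give an algorithm that decides whether there is any perfect power in the sequence, lists the prime exponents that occur, and finds the first occurrence of each.

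More generally, let $P$ be integral or not, and consider $B_n=ctu^\ell$, where $c$ is given and $t$ is an unknown integer with a bounded number of prime factors. We show that solubility is decidable, and that the prime $\ell$ is effectively bounded unless there is a solution with $u=1$. For integral $P$ the finiteness of the set of perfect powers remains open, but we show that $O(X/\log X)$ of the first $X$ terms are perfect powers. In place of modularity we use the quantitative Mordell theorem of Yu, Yuan and Zhou.
\end{abstract}

\maketitle

\section{Introduction}

Perfect powers in binary recurrence sequences can be found effectively, thanks to the theory of linear forms in logarithms.
\begin{itemize}
\item Peth\H{o} \cite{Petho}, and Shorey and Stewart \cite{ShoreyStewart}, gave effective bounds for the perfect powers in a non-degenerate binary recurrence sequence.
\item Combining that theory with the modular method, Bugeaud, Mignotte and Siksek \cite{BMS} listed all perfect powers among the Fibonacci and Lucas numbers.
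\end{itemize}

Here we ask how much can be done effectively for the elliptic analogues of these sequences. Throughout, $E/\Q$ is an elliptic curve with a fixed equation
\begin{equation}\label{eqn:model}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in\Z,
\end{equation}
of discriminant $\Delta$, and $P\in E(\Q)$ has infinite order. The denominator of $x(nP)$ is the square of a positive integer $B_n$, and $(B_n)_{n\ge1}$ is the \emph{elliptic divisibility sequence} generated by $P$. The point $P$ is \emph{integral} if $B_1=1$. The subject begins with the following consequence of Faltings' theorem, obtained in \cite{ERS}.

\begin{theorem}[Everest, Reynolds and Stevens]\label{thm:ERS}
Given $\ell\ge2$, the set of $n$ such that $B_n$ is an $\ell$-th power is finite.
\end{theorem}

The same authors asked whether the set stays finite when $\ell$ varies. Reynolds \cite{Reynolds} showed that it does if $B_1$ is divisible by $2$ or $3$, and also for non-integral points on the curves $y^2=x^3+d$. Alfaraj \cite{Alfaraj} treated non-integral points on $y^2=x(x^2+b)$ with $b>0$. Nowroozi and Siksek \cite{NS} then constructed a Frey curve for a general equation \eqref{eqn:model} and proved the following.

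\begin{theorem}[Nowroozi and Siksek]\label{thm:NS}
Suppose that \textup{(i)} $B_1>1$, \textup{(ii)} $\Delta>0$, and \textup{(iii)} $P$ lies on the identity component of $E(\R)$. Then $B_n$ is a perfect power for only finitely many $n$.
\end{theorem}

They also removed (ii) and (iii) under Serre's modularity and uniformity conjectures and the Ramanujan--Petersson conjecture over number fields. For products of terms, with the exponent fixed, see \cite{Bhakta,HLS,Kym}.

As its authors point out, Theorem~\ref{thm:NS} is ineffective for two reasons. The bound for the exponent depends on the set of non-modular $j$-invariants over a totally real field, and each remaining exponent is handled by Theorem~\ref{thm:ERS}. Even a computable bound for the exponent would therefore not tell us whether a given sequence contains a perfect power, or just whether it contains a cube. Our first theorem solves this decision problem, without (ii) and (iii). Put
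\[
h_E=\log\max(3,|a_1|,\dots,|a_6|),\qquad H=h_E+\hh(P),
\]
where $\hh$ is the canonical height.

\begin{theorem}\label{thm:Main1}
Suppose $B_1>1$, and let $q$ be a prime dividing $B_1$.
\begin{enumerate}[(a)]
\item There is an algorithm, with input $E$ and $P$, that decides whether $(B_n)_{n\ge1}$ contains a perfect power. It lists the primes $\ell$ for which some $B_n$ is an $\ell$-th power, and for each of them it finds the least such index $n_\ell$. Every other such index is a multiple of $n_\ell$.
\item For every $\varepsilon>0$, these primes satisfy
\[
\ell\le\max\bigl(|\Delta|^{\varepsilon},\,q^{C(\varepsilon)}H\bigr),
\]
where $C(\varepsilon)$ is effectively computable and depends only on $\varepsilon$.
\item The number of perfect powers in the sequence is finite, and is effectively bounded in terms of $E$ and $P$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark.}
Suppose that the group of rational points of $y^2=x^3+a_4x+a_6$ is infinite cyclic, with a known generator. Then part (a) decides whether
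\[
y^2=x^3+a_4xz^{4\ell}+a_6z^{6\ell},\qquad \gcd(x,z)=1,\quad z\ne0,
\]
has an integer solution, either for a given prime $\ell$ or with $\ell$ among the unknowns. (If the generator is integral there is a solution with $z=1$.)

\medskip

Theorem~\ref{thm:Main1} is a special case of a result in which $P$ may be integral and the power may be multiplied by an unknown cofactor. Write $\omega(N)$ for the number of distinct prime factors of $N$. Given integers $c\ge1$ and $k\ge0$, consider the equation
\begin{equation}\label{eqn:main}
B_n=c\,t\,u^{\ell},\qquad \omega(t)\le k,
\end{equation}
in positive integers $n,t,u$ and primes $\ell$. Neither the primes dividing $t$ nor their exponents are prescribed. Let $n(c)$ be the least index $n$ with $c\mid B_n$, and put $D=B_{n(c)}/c$. Equation \eqref{eqn:main} has a solution with $u=1$ exactly when $\omega(D)\le k$, and in that case every $\ell$ occurs. This is the only obstruction to bounding $\ell$.

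\begin{theorem}\label{thm:Main2}
Let $P$ be any point of infinite order, and let $c\ge1$ and $k\ge0$.
\begin{enumerate}[(a)]
\item For each prime $\ell$, one can compute a finite set of indices of solutions of \eqref{eqn:main} with exponent $\ell$, such that the index of every solution with exponent $\ell$ is a multiple of one of them. If $k=0$ the set has at most one element.
\item If \eqref{eqn:main} has no solution with $u=1$, then $\ell$ is effectively bounded in terms of $E$, $P$, $c$ and $k$.
\item If, in addition, at least $k$ primes divide $D$ exactly once, then only finitely many $n$ occur in solutions, and their number is effectively bounded.
\end{enumerate}
In particular, the solubility of \eqref{eqn:main} is decidable for all $E$, $P$, $c$ and $k$.
\end{theorem}

For example, $B_n=cu^\ell$ has finitely many solutions whenever $c$ is not a term of the sequence. When $P$ is integral, $c=1$ is a term, and we have not been able to answer the question of Everest, Reynolds and Stevens. We do show that perfect powers are then at least as rare as primes, up to a constant.

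\begin{theorem}\label{thm:Main3}
Let $P$ be any point of infinite order. The number of $n\le X$ for which $B_n$ is a perfect power is $O(X/\log X)$. More precisely, there is an integer $d_0$, and for each $\varepsilon>0$ there is $\delta>0$, such that all but $O(X^\varepsilon)$ of these $n$ have no divisor in $[d_0,X^\delta]$. The constants may depend on $E$ and $P$, and those in the second assertion, other than $d_0$, on $\varepsilon$.
\end{theorem}

The proofs play two facts against each other. The first is that the index of a perfect power is forced to have many divisors: if $d\mid n$, and a prime occurs in $B_d$ to an unsuitable power, then that prime divides $n/d$. For a prime factor of $B_1$ this observation is already central to \cite{Reynolds,Alfaraj,NS}, and we iterate it. The second, which is the main new step, is that the index cannot have many divisors. From a \emph{single} solution $n$ we produce at least $\sqrt{\tau(n^*)}$ rational points on a small set of cyclic covers of $\PP^1$, where $\tau$ is the divisor function and $n^*$ is $n$ with a few primes removed. A bound for the \emph{number} of rational points then shows that the forcing process must stop within a computable time. No bound for the heights of rational points is needed.

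Section~\ref{sec:background} collects facts about the sequence and introduces an auxiliary rational function. Section~\ref{sec:prelim} bounds the number of rational points on cyclic covers of $\PP^1$. In Section~\ref{sec:key} we state the bound for the number of divisors (Proposition~\ref{prop:key}) and deduce Theorems~\ref{thm:Main1} and~\ref{thm:Main2}. That proposition is proved in Section~\ref{sec:prop}, and Theorem~\ref{thm:Main3} in Section~\ref{sec:integral}.

\section{Background}\label{sec:background}

We write $\Omega(N)$ for the number of prime factors of $N$ counted with multiplicity, and
\[
\omega_\ell(N)=\#\{p \;:\; \ell\nmid v_p(N)\}.
\]
In this section, implied constants are absolute and effectively computable.

\begin{proposition}\label{prop:div}
Let $d,e\ge1$ and let $p$ be a prime.
\begin{enumerate}[(i)]
\item $\gcd(B_d,B_e)=B_{\gcd(d,e)}$, and every positive integer divides some term.
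\item If $p\mid B_d$ and $p\nmid e$, then $v_p(B_{de})=v_p(B_d)$.
\item If $p\mid B_d$, then $v_p(B_{pd})\ge v_p(B_d)+1$. Equality holds if $p$ is odd or $v_p(B_d)\ge2$.
\end{enumerate}
\end{proposition}

These are standard consequences of the formal group law; see \cite[Chapters IV and VII]{AEC} or \cite[Chapter IV]{Streng}. In particular,
\begin{equation}\label{eqn:odd}
v_p(B_{de})=v_p(B_d)+v_p(e)\qquad\text{if $p$ is odd and $p\mid B_d$.}
\end{equation}

Let $h$ be the absolute logarithmic height. We normalise $\hh$ as in \cite[Theorem 1.1]{SilvermanDiff}, which gives
\begin{equation}\label{eqn:heights}
\bigl|\hh(Q)-\tfrac12h(x(Q))\bigr|\ll h_E\qquad\text{for all $Q\in E(\overline{\Q})$, $Q\ne O$.}
\end{equation}

We also use the N\'eron local height $\lambda$ attached to a normalised discrete valuation $v$ of a number field. It does not depend on the Weierstrass equation. Let $\psi_a$ be the $a$-th division polynomial, a function on $E$ with divisor $\sum_{T\in E[a]}(T)-a^2(O)$. Whenever all terms are finite,
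\begin{align}
\lambda(aQ)&=a^2\lambda(Q)+v(\psi_a(Q))-\tfrac{a^2-1}{12}v(\Delta),\label{eqn:mult}\\
\lambda(Q+T)+\lambda(Q-T)&=2\lambda(Q)+2\lambda(T)+v(x(Q)-x(T))-\tfrac16v(\Delta).\label{eqn:par}
\end{align}
If the equation is minimal at $v$, then
\begin{equation}\label{eqn:mu}
\lambda(Q)=\max\bigl(0,-\tfrac12v(x(Q))\bigr)+\mu(Q),\qquad |\mu(Q)|\le\tfrac1{12}v(\Delta),
\end{equation}
and $\mu(Q)$ depends only on the image of $Q$ in the component group. That group has order at most $\max(4,v(\Delta))$, and is trivial if $v(\Delta)=0$. For these facts see \cite[Chapter VI and its exercises]{Advanced}, \cite[Chapter 11, Theorem 5.1]{Lang} and \cite[Theorem 4.1]{SilvermanDiff}.

For primes $a$ and $b$, possibly equal, put
\begin{equation}\label{eqn:beta}
\beta_d=\frac{B_{abd}}{B_{ad}}\left(\frac{B_d}{B_{bd}}\right)^{a^2}.
\end{equation}
The exponents in \eqref{eqn:beta} add up to zero, so a prime $p\nmid ab$ that already divides $B_d$ does not occur in $\beta_d$. The next lemma says that $\beta_d$ is nearly the value of a fixed rational function.

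\begin{lemma}\label{lem:theta}
Let $Z$ be the set of $x$-coordinates of the non-zero points of $E[ab]$. There is a rational function
\[
\theta(x)=b^{1-a^2}\prod_{z\in Z}(x-z)^{e_z}\in\Q(x)
\]
with the following properties.
\begin{enumerate}[(a)]
\item $\sum e_z=0$, $\sum|e_z|\le(ab)^2$, and at least six of the $e_z$ equal $1$.
\item The numbers $\gamma_d=\theta(x(dP))/\beta_d$, for $d\ge1$, take at most $2\Delta^2$ values, and $|v_p(\gamma_d)|\le a^2v_p(\Delta)$ for every prime $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Theta(Q)=\psi_a(bQ)/\psi_a(Q)$ is even, so $\Theta=\theta\circ x$ for some $\theta\in\Q(x)$. Its divisor is
\[
\sum_{T\in E[ab]}(T)-a^2\sum_{T\in E[b]}(T)-\sum_{T\in E[a]}(T)+a^2(O).
\]
The point $O$ does not appear in it, and comparing leading terms at $O$ gives $\Theta(O)=b^{1-a^2}$. The zeros of $\Theta$ are the points of exact order $ab$, and they are simple. There are at least $12$ and at most $(ab)^2$ of them, and none has order $2$. As $\sum|e_z|=2\deg\theta=\deg\Theta$, this proves (a).

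Take a global minimal equation, with coordinate $x'$, discriminant $\Delta'$ and sequence $(B'_j)$. Then $x-\kappa^2x'$ is an integer constant and $\Delta=\kappa^{12}\Delta'$, for some positive integer $\kappa$. Hence $B'_j=g_jB_j$, where $g_j=\gcd(B_j',\kappa)$. For $v=v_p$, equations \eqref{eqn:mult} and \eqref{eqn:mu} give
\begin{gather*}
v_p(\Theta(dP))=\lambda(abdP)-\lambda(adP)+a^2\lambda(dP)-a^2\lambda(bdP),\\
\lambda(jP)-v_p(B_j)=v_p(g_j)+\mu(jP),
\end{gather*}
with $\mu$ taken on the minimal equation. The last quantity is at most $v_p(\Delta)/12$ in absolute value, which gives the bound for $v_p(\gamma_d)$. Moreover $\gamma_d$ is determined by its sign, by the images of $dP$ in the component groups, and by four divisors of $\kappa$. Since $\max(4,v_p(\Delta'))\le p^{2v_p(\Delta')}$ for $p\mid\Delta'$, there are at most $2\Delta'^2\kappa^4\le2\Delta^2$ possibilities.
\end{proof}

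Silverman \cite[Lemma 9]{SilvermanABC} proved that all but finitely many terms have a prime factor dividing no earlier term. We need a quantitative substitute along the powers of a prime.

\begin{lemma}\label{lem:newprimes}
There is an absolute effective constant $C_0>0$ with the following property. Let $q$ be a prime dividing $B_1$, and let $N\ge1$. Then for some $J\ge2N$, the term $B_{q^J}$ has at least $N$ prime factors other than $q$, and
\[
\log_2B_{q^J}\le q^{4N+C_0}H.
\]
\end{lemma}

\begin{proof}
Let $d=q^j$ with $j\ge1$, so that $q^2\mid B_d$. Suppose that every prime factor of $B_{q^2d}$ divides $B_d$. By Proposition~\ref{prop:div}, $B_{qd}=qB_d$ and $B_{q^2d}=q^2B_d$. Taking $a=b=q$ in Lemma~\ref{lem:theta}, we have $\beta_d=q^{1-q^2}$, so $x(dP)$ is a root of the non-zero polynomial
\[
\prod_{e_z>0}(x-z)^{e_z}-\gamma_d\prod_{e_z<0}(x-z)^{-e_z}.
\]
By \eqref{eqn:heights}, $h(z)\ll h_E$ for $z\in Z$. Also $h(\gamma_d)\le q^2\log|\Delta|\ll q^2h_E$. So the polynomial, and therefore each of its roots, has height $\ll q^4h_E$. Thus $\hh(dP)\le C_1q^4h_E$ for an absolute effective $C_1\ge1$.

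Let $j_0$ be the least $j\ge1$ with $\hh(q^jP)>C_1q^4h_E$. Then $\hh(q^{j_0}P)\le C_1q^6H$. We have shown that for $j\ge j_0$, some prime divides $B_{q^{j+2}}$ but not $B_{q^j}$. Hence $J=j_0+2N$ provides $N$ primes other than $q$, and \eqref{eqn:heights} gives $\log B_{q^J}\ll q^{4N+6}H$.
\end{proof}

\section{Preliminaries on Rational Points of Cyclic Covers}\label{sec:prelim}

The deep input to our proofs is the following explicit form of the uniform Mordell theorem \cite[Theorem 1.3]{YYZ}.

\begin{theorem}[Yu, Yuan and Zhou]\label{thm:YYZ}
Let $\cX$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over a number field $F$, whose Jacobian has rank $r$ over $F$. Then
\[
\#\cX(F)\le10^{13}g^8\left(1+\frac{3\log g}{g}\right)^{r}\le10^{13}g^{8+3r/g}.
\]
\end{theorem}

As noted in \cite{YYZ}, this is polynomial in $g$ when $r/g$ is bounded. We control $r/g$ for cyclic covers of $\PP^1$ by the descent of Poonen and Schaefer \cite{PS}.

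\begin{proposition}\label{prop:points}
Let $\ell$ be a prime, and let $S$ be a finite set of primes containing $\ell$. Let $L/\Q$ be a finite Galois extension unramified at the primes outside $S$, and let $F\subseteq L$ be a subfield. Let $Z\subset L$ be finite, and let
\[
\phi(x)=\gamma\prod_{z\in Z}(x-z)^{e_z}\in F(x),\qquad \gamma\ne0,\quad\sum e_z=0,
\]
where at least six of the $e_z$ equal $\pm1$. Suppose that at every prime of $L$ not above $S$, the elements of $Z$ are integral and pairwise incongruent, and the valuation of $\gamma$ is divisible by $\ell$. Put $U=[L:\Q]\prod_{p\in S}p$. Then the number of $x\in F\smallsetminus Z$ with $\phi(x)\in(F^\times)^\ell$ is at most
\[
\exp\left(80\,[F:\Q]\,\frac{\log U}{\log\ell}\,\log(\ell\,\#Z)\right).
\]
\end{proposition}

\begin{proof}
Let $\cX/F$ be the smooth projective curve with affine equation $w^\ell=\phi(x)$, and let $J$ be its Jacobian. The cover $\cX\to\PP^1$ is branched exactly over $Z'=\{z\in Z:\ell\nmid e_z\}$. With $s=\#Z'\ge6$, the genus is
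\[
g=(\ell-1)(s-2)/2\ge2 .
\]
At a prime not above $S$ we can rescale $w$ to make $\gamma$ a unit. The cover is then tame and its branch points stay distinct on reduction, so $\cX$ and $J$ have good reduction there.

Let $\zeta$ be a primitive $\ell$-th root of unity and $K=F(\zeta)$. The automorphism $\sigma:w\mapsto\zeta w$ gives an action of $\Z[\zeta]$ on $J$ over $K$. Put $\pi=1-\zeta$, and let $\rho$ be the dimension of $J(K)\otimes\Q$ over $\Q(\zeta)$. The group $\Gal(K/F)$ acts semilinearly on this space, so by Galois descent the rank of $J(F)$ is
\begin{equation}\label{eqn:rank}
r=\rho\,(\ell-1)/[K:F].
\end{equation}
Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and the infinite places, and write $h^i(\cdot)=\dim_{\F_\ell}H^i(G,\cdot)$. The Kummer sequence for $\pi$ gives
\[
\rho\le\dim_{\F_\ell}J(K)/\pi J(K)\le h^1(J[\pi]).
\]

Let $M=\F_\ell^{Z'}$ be the permutation module, and let $M_0$ be the submodule of vectors with sum zero. Let $R_z$ be the point of $\cX$ above $z\in Z'$. A divisor $\sum n_zR_z$ of degree zero is fixed by $\sigma$, and the divisors $\ell(R_z-R_{z'})$ are principal. This gives a $G$-homomorphism $M_0\to J[\pi]$. If $\sum n_zR_z$ is the divisor of a function, then that function is an eigenvector of $\sigma$, hence a power of $w$ times a rational function of $x$. So the kernel lies in the line spanned by the invariant vector $(e_z)_{z\in Z'}$. As $\dim M_0=s-1$ and $\dim J[\pi]=2g/(\ell-1)=s-2$, we obtain exact sequences
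\[
0\to\F_\ell\to M_0\to J[\pi]\to0,\qquad 0\to M_0\to M\to\F_\ell\to0 .
\]
It follows that $\rho\le h^1(M)+1+h^2(\F_\ell)$.

For a field $K'$ between $K$ and $L(\zeta)$, let $\eta(K')$ be the number of places of $K'$ that are infinite or above $S$, plus $\dim_{\F_\ell}\Cl(K')/\ell$. Let $K_1,K_2,\dots$ be the extensions of $K$ corresponding to the orbits of $G$ on $Z'$, so that $\sum[K_i:K]=s$. Over $K$ we have $\F_\ell\cong\mu_\ell$. Shapiro's lemma and the Kummer sequence for $S$-units (see \cite[Proposition 8.3.11]{NSW}) give $h^1(M)\le\sum\eta(K_i)$ and $h^2(\F_\ell)\le\eta(K)-1$. Therefore
\begin{equation}\label{eqn:rho}
\rho\le\eta(K)+\sum_i\eta(K_i).
\end{equation}

We now estimate $\eta(K')$. Put $d=[K':\Q]$ and $\xi=\log U/\log\ell\ge1$. Since $\zeta\in K'$, every prime of $K'$ has norm at least $\ell$. Hence at most $d\log p/\log\ell$ primes lie above $p$, and there are at most $2d\xi$ places that are infinite or above $S$. By \cite[Proposition 6]{Serre}, the root discriminant of the Galois field $L(\zeta)$ is at most $[L(\zeta):\Q]\prod_{p\in S}p\le U^2$. The same bound holds for its subfield $K'$. By Minkowski's theorem, each ideal class of $K'$ contains an integral ideal of norm at most $U^d$. Comparing with the Dedekind zeta function at $2$, we get
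\[
\#\Cl(K')\le U^{2d}\zeta_{K'}(2)\le U^{2d}\,2^d\le U^{3d}.
\]
Thus $\eta(K')\le5d\xi$.

By \eqref{eqn:rank} and \eqref{eqn:rho}, $r\le5(s+1)(\ell-1)[F:\Q]\xi$. Since $s\ge6$, this gives $3r/g\le53[F:\Q]\xi$. Theorem~\ref{thm:YYZ} now yields
\[
\log\#\cX(F)\le30+\bigl(8+53[F:\Q]\xi\bigr)\log g
\]
when $\cX(F)$ is non-empty. The proposition follows, because $g\le\ell\,\#Z$ and $\log(\ell\,\#Z)>2$.
\end{proof}

As a first application we record a form of Theorem~\ref{thm:ERS} with polynomial dependence on the exponent. The passage to curves follows the idea of \cite{ERS}. For a fixed exponent, Bhakta \cite[Section 2]{Bhakta} has used uniform Mordell in a similar way.

\begin{lemma}\label{lem:count}
Let $W$ be a finite set of primes. Either let $b=1$ and $G_d=B_d$, or let $b$ be a prime and $G_d=B_{bd}/B_d$. There is an effective constant $A$, depending on $E$, $P$, $W$ and $b$, such that for every prime $\ell$, at most $\ell^A$ integers $d\ge1$ satisfy
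\begin{equation}\label{eqn:outside}
\ell\mid v_p(G_d)\quad\text{for all }p\notin W.
\end{equation}
\end{lemma}

\begin{proof}
Choose $P'$ with $4P'=P$, and let $L=\Q(P',E[4b])$. Let $S_0$ consist of $W$ and the primes dividing $2b\Delta$. Then $L/\Q$ is Galois and unramified at the primes outside $S_0$. Choose points $T_1,\dots,T_6$ of exact order $4b$ with distinct $x$-coordinates $z_1,\dots,z_6$. Reduction is injective on $E[4b]$ away from $S_0$, so the $z_i$ are integral and pairwise incongruent there. Put
\[
\phi(x)=\frac{(x-z_1)(x-z_2)(x-z_3)}{(x-z_4)(x-z_5)(x-z_6)}.
\]

Let $d$ satisfy \eqref{eqn:outside}, put $Q=dP'$, and let $v$ be a valuation of $L$ above $p\notin S_0$. Here $\lambda=\max(0,-v(x)/2)$ and $\lambda(T_i)=0$. By \eqref{eqn:par}, $v(\phi(x(Q)))$ is a signed sum of the numbers $\lambda(Q\pm T_i)$, since the terms $\lambda(Q)$ cancel. Suppose $\lambda(Q\pm T_i)>0$. Multiplication by $4b$ is an automorphism of the formal group at $v$, so
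\[
\lambda(Q\pm T_i)=\lambda(bdP)=v_p(B_{bd}).
\]
If $b>1$ we also have $p\nmid B_d$, because $dP=4Q$ has the same reduction as $\mp4T_i\ne O$. In both cases $\lambda(Q\pm T_i)=v_p(G_d)$, which is divisible by $\ell$.

So all valuations of $\phi(x(Q))$ away from $S_0$ are divisible by $\ell$. The classes in $L^\times/(L^\times)^\ell$ with this property number at most $\ell^{s_0}\#\Cl(L)$, where $s_0$ counts the places of $L$ that are infinite or above $S_0$. For a representative $\gamma$ of each class, apply Proposition~\ref{prop:points} to $\gamma^{-1}\phi$, with $F=L$ and $S=S_0\cup\{\ell\}$. It leaves $\ell^{O(1)}$ possibilities for $x(Q)$, with an effective implied constant. As $x(dP')$ determines $d$, the lemma follows.
\end{proof}

\section{A Key Proposition and the Proofs of Theorems~\ref{thm:Main1} and~\ref{thm:Main2}}\label{sec:key}

The following proposition says that if $B_n$ is close to an $\ell$-th power, then $n$ has few divisors. The bound does not depend on $P$, nor on the identity of the exceptional primes counted by $\omega_\ell(B_n)$.

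\begin{proposition}\label{prop:key}
Let $\ell$ be a prime and $k\ge0$, and suppose $\omega_\ell(B_n)\le k$. Let $m$ be a divisor of $n$ with $\Omega(m)=2k+4$, let $R$ be the product of the primes dividing $m$, and let $n^*$ be the largest divisor of $n$ coprime to $m$. Then
\begin{equation}\label{eqn:key}
\log\tau(n^*)\le2\,\omega(m)\log\ell+6000\,\frac{\log(\ell R)}{\log\ell}\,\log(\ell R|\Delta|).
\end{equation}
\end{proposition}

We postpone the proof to Section~\ref{sec:prop}, and first use the proposition to bound the exponent.

\begin{lemma}\label{lem:exponent}
For each $\varepsilon>0$ there is an effective constant $C(\varepsilon)$ with the following property. Let $q$ and $\ell$ be primes with $q\mid B_1$. If $v_q(B_n)\ge\ell$ and $\omega_\ell(B_n)\le k$, then
\[
\ell\le\max\bigl(|\Delta|^\varepsilon,\,q^{4k+C(\varepsilon)}H\bigr).
\]
\end{lemma}

\begin{proof}
Fix an integer $N_0>4+24000(2+1/\varepsilon)$. Apply Lemma~\ref{lem:newprimes} with $N=k+N_0+1$ to obtain $J$. It suffices to derive a contradiction from
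\[
\ell>\max\bigl(|\Delta|^\varepsilon,\,2q^{4N+C_0}H\bigr).
\]
Under this assumption, every prime occurs in $B_{q^J}$ with exponent less than $\ell/2$.

Put $j=v_q(n)$. By Proposition~\ref{prop:div}(ii), $v_q(B_{q^j})=v_q(B_n)\ge\ell$. Hence $j>J$, so $q^J\mid n$ and $B_{q^J}\mid B_n$. At least $N_0$ odd primes $p\ne q$ divide $B_{q^J}$ and satisfy $\ell\mid v_p(B_n)$. For each of these, \eqref{eqn:odd} gives
\[
v_p(n)=v_p(B_n)-v_p(B_{q^J})>\ell/2>\sqrt{\ell}.
\]

As $J\ge2k+4$, we may take $m=q^{2k+4}$ in Proposition~\ref{prop:key}. We have just seen that $\tau(n^*)\ge\ell^{N_0/2}$. Since $R=q<\ell$ and $|\Delta|<\ell^{1/\varepsilon}$, inequality \eqref{eqn:key} gives $N_0/2\le2+12000(2+1/\varepsilon)$. This contradicts the choice of $N_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main2}]
By Proposition~\ref{prop:div}(i), the index $n(c)$ can be found by a search, and $c\mid B_n$ if and only if $n(c)\mid n$. Replacing $P$ by $n(c)P$, we may assume that $c\mid B_1$ and $D=B_1/c$. Then $D$ divides $B_n/c$ for all $n$, which shows that there is a solution with $u=1$ exactly when $\omega(D)\le k$.

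Call $n$ an \emph{$\ell$-solution} if $\omega_\ell(B_n/c)\le k$. This is equivalent to \eqref{eqn:main} holding for some $t$ and $u$. It implies $\omega_\ell(B_n)\le k'$, where $k'=k+\omega(c)$.

\smallskip
(a) Fix $\ell$. We construct a rooted tree whose vertices are labelled by positive integers. The root has label $1$, and each child is labelled by a prime times the label of its parent. A vertex with label $d$ is treated by the first of the following rules that applies.
\begin{enumerate}[(1)]
\item If $d$ is an $\ell$-solution, record $d$ and give the vertex no children.
\item Suppose $\Omega(d)\ge2k'+4$. Let $m$ be the label with $\Omega(m)=2k'+4$ on the path from the root to the vertex, and let $d^*$ be the largest divisor of $d$ coprime to $m$. If $\tau(d^*)$ exceeds a fixed computable integer upper bound for the exponential of the right side of \eqref{eqn:key}, give the vertex no children.
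\item Otherwise, take the $k+1$ smallest primes $p$ with $\ell\nmid v_p(B_d/c)$, and give the vertex the children $pd$.
\end{enumerate}

We claim that the tree is finite. Consider a path from the root and a prime $p$ used along it. The prime $p$ divides $B_d$ at the vertex where it is first used. From there on, by Proposition~\ref{prop:div}, $v_p(B_d)$ changes only when $p$ is used, and at each use after the first it increases by exactly $1$. Since $p$ cannot be used when $\ell\mid v_p(B_d/c)$, it is used at most $\ell$ times. An infinite path would therefore involve infinitely many primes. Then $\tau(d^*)$ would tend to infinity along it while $m$ stays fixed, and rule (2) would apply. So there is no infinite path. By K\"onig's lemma the tree is finite, and the construction terminates.

Now let $n$ be an $\ell$-solution, and suppose that a vertex has a label $d\mid n$ which is not an $\ell$-solution. Rule (2) does not apply, by Proposition~\ref{prop:key}, since $m\mid n$ and $d^*\mid n^*$. At least one of the $k+1$ primes $p$ in rule (3) satisfies $\ell\mid v_p(B_n/c)$. For this prime we have $p\mid B_d$ and $v_p(B_n)\ne v_p(B_d)$. Hence $p\mid n/d$ by Proposition~\ref{prop:div}(ii), and the child $pd$ also divides $n$. Starting at the root and repeating, we reach a recorded divisor of $n$. So the recorded labels form the required set. If $k=0$ the tree is a path, and at most one label is recorded.

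\smallskip
(b) Here $\omega(D)>k$. So in any solution of \eqref{eqn:main}, some prime $q\mid D$ does not divide $t$. As $D\mid tu^\ell$, we have $q\mid u$, and thus $v_q(B_n)\ge\ell$. Lemma~\ref{lem:exponent}, with $k'$ in place of $k$, bounds $\ell$.

\smallskip
(c) By (b) it is enough to bound the number of $\ell$-solutions for a fixed $\ell$. Let $W_0$ be a set of $k$ primes dividing $D$ exactly once, and let $W$ consist of $W_0$ and the primes dividing $c$. Let $n$ be an $\ell$-solution, and let $b_1,\dots,b_j$ be the primes of $W_0$ that divide $n$. The other $k-j$ primes of $W_0$ divide $B_n/c$ exactly once, by Proposition~\ref{prop:div}(ii). So at most $j$ primes $p\notin W$ satisfy $\ell\nmid v_p(B_n)$.

Put $n_i=n/(b_1\cdots b_i)$ for $0\le i\le j$, and write
\[
B_n=B_{n_j}\prod_{i=1}^{j}\frac{B_{b_in_i}}{B_{n_i}}.
\]
By Proposition~\ref{prop:div}(ii), a prime outside $W$ divides at most one of these $j+1$ factors. Hence one of the factors satisfies \eqref{eqn:outside}. Lemma~\ref{lem:count} effectively bounds the number of possibilities for the corresponding $n_i$. Summing over the subsets of $W_0$ and over $i$ bounds the number of $n$.

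\smallskip
For the last assertion of the theorem, first test whether $\omega(D)\le k$. If so, \eqref{eqn:main} is soluble. If not, apply (a) to each prime up to the bound in (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main1}]
If $B_n$ is an $\ell$-th power then $v_q(B_n)\ge\ell$, so part (b) is the case $k=0$ of Lemma~\ref{lem:exponent}. Parts (a) and (c) are the case $c=1$, $k=0$ of Theorem~\ref{thm:Main2}.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:prop}

Keep the notation of the proposition, and put
\[
\Lambda=\frac{\log(\ell R)}{\log\ell}\,\log(\ell R|\Delta|).
\]
Write $m=m_1\cdots m_{k+2}$, where each $m_i$ is a product of two primes. Put $n_0=n$ and $n_i=n/(m_1\cdots m_i)$. For $1\le i\le k+2$ let
\[
\cL_i=\{p \;:\; p\mid B_{n_{i-1}},\ p\nmid B_{n_i}\}.
\]
These sets of primes are pairwise disjoint, since $B_{n_i}\mid B_{n_{i-1}}$. Call $i$ \emph{clean} if $\ell\mid v_p(B_n)$ for all $p\in\cL_i$. As $\omega_\ell(B_n)\le k$, at least two values of $i$ are clean.

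\begin{lemma}\label{lem:clean}
Let $i$ be clean. The number of divisors $e$ of $n^*$ with no prime factor in $\cL_i$ is at most $\ell^{\omega(m)}\exp(3000\Lambda)$.
\end{lemma}

\begin{proof}
Write $m_i=ab$ with $a$ and $b$ prime. For a divisor $e$ as in the statement, put $d=n_i/e$. This is an integer, and since $e$ is coprime to $m$,
\begin{equation}\label{eqn:gcd}
abd\mid n_{i-1},\qquad\gcd(abd,n_i)=d.
\end{equation}
We claim that the number $\beta_d$ in \eqref{eqn:beta} satisfies
\begin{equation}\label{eqn:claim}
\ell\mid v_p(\beta_d)\quad\text{for every prime }p\nmid m.
\end{equation}
Consider the valuations at $p$ of the four terms $B_d$, $B_{ad}$, $B_{bd}$, $B_{abd}$. If $p\nmid B_{abd}$, they all vanish. If $p\mid B_d$, they are all equal, by Proposition~\ref{prop:div}(ii). In both cases $v_p(\beta_d)=0$.

There remains the case where $p\mid B_{abd}$ and $p\nmid B_d$. By \eqref{eqn:gcd} and Proposition~\ref{prop:div}(i), we then have $p\mid B_{n_{i-1}}$ and $p\nmid B_{n_i}$. So $p\in\cL_i$, and therefore $p\nmid e$. It follows that $p$ does not divide $n/d=m_1\cdots m_i\,e$. By Proposition~\ref{prop:div}(ii), each of the four valuations is either $0$ or $v_p(B_n)$. The latter is divisible by $\ell$, because $i$ is clean. This proves \eqref{eqn:claim}.

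Let $S$ be the set of primes dividing $\ell m\Delta$, and let $\theta$ and $Z$ be as in Lemma~\ref{lem:theta}. By that lemma and \eqref{eqn:claim}, there is a set $\Gamma$ of rational $S$-units, independent of $e$, such that
\[
\#\Gamma\le2\Delta^2\ell^{\omega(m)},\qquad\theta(x(dP))\in\Gamma\cdot(\Q^\times)^\ell .
\]
For $\gamma\in\Gamma$, apply Proposition~\ref{prop:points} to $\gamma^{-1}\theta$, with $F=\Q$ and $L=\Q(E[ab])$. Its hypotheses hold: $L$ is unramified at the primes outside $S$, reduction is injective on $E[ab]$ at those primes, and $\gamma^{-1}b^{1-a^2}$ is an $S$-unit. As $ab\le R^2$, we have
\[
\ell\,\#Z\le(\ell R)^4,\qquad U\le(ab)^4\,\ell R|\Delta|\le(\ell R|\Delta|)^9 .
\]
So each $\gamma$ accounts for at most $\exp(2880\Lambda)$ values of $x(dP)$. Distinct $e$ give distinct values, since $P$ has infinite order. The lemma follows, as $2\Delta^2\le\exp(2\Lambda)$.
\end{proof}

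\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $i\ne j$ be clean. Write $n^*=n'n''$, where $n'$ has no prime factor in $\cL_i$ and all prime factors of $n''$ lie in $\cL_i$. Then $n''$ has no prime factor in $\cL_j$. Applying Lemma~\ref{lem:clean} to $i$ and to $j$ gives
\[
\tau(n^*)=\tau(n')\,\tau(n'')\le\ell^{2\omega(m)}\exp(6000\Lambda).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:Main3}}\label{sec:integral}

By Silverman's theorem \cite[Lemma 9]{SilvermanABC}, there is $d_0$ such that $B_d$ has an odd prime factor for every $d\ge d_0$. Let $A$ be the constant of Lemma~\ref{lem:count} for $b=1$ and $W=\emptyset$. Given $\varepsilon>0$, put
\[
\delta=\frac{\varepsilon}{3(A+1)},\qquad Y=X^{3\delta}.
\]
By that lemma, the number of $n$ for which $B_n$ is an $\ell$-th power for some prime $\ell\le Y$ is at most $Y^{A+1}=X^\varepsilon$.

Now suppose that $n\le X$ and that $B_n$ is an $\ell$-th power with $\ell>Y$. Suppose also that $n$ has a divisor $d\in[d_0,X^\delta]$, and let $p$ be an odd prime factor of $B_d$. By \eqref{eqn:odd} and \eqref{eqn:heights},
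\[
X^{3\delta}<\ell\le v_p(B_n)=v_p(B_d)+v_p(n/d)\ll X^{2\delta}H+\log X .
\]
This is impossible for large $X$, which proves the second assertion of the theorem.

Take $\varepsilon=1/2$. By Brun's or Selberg's sieve \cite{HR}, the number of $n\le X$ with no prime factor in $[d_0,X^\delta]$ is $O(X/\log X)$. The first assertion follows.\qed

\section{Final Remarks}

\subsection*{The limits of effectivity}
When a sequence with $B_1>1$ has no perfect powers, Theorem~\ref{thm:Main1} proves this in finite time. Otherwise it finds the first $\ell$-th power for each $\ell$, which need not be $B_1$. For example, the point $(1/4,-5/8)$ on $y^2+y=x^3-x$ has $B_1=2$ and $B_2=4$. We bound the number of later $\ell$-th powers, but not their indices. Applying the theorem to $dP$ does decide, for any given $d$, whether some perfect power has index divisible by $d$. The algorithm is not meant to be practical, since the labels in the tree may grow exponentially at each step.

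\subsection*{Integral points}
Theorem~\ref{thm:Main2} shows that non-integrality matters only because it excludes a solution with $u=1$. If $B_1=1$, nothing forces the index of a perfect power to be composite, and Proposition~\ref{prop:key} gives no information about a prime index. This is why Theorem~\ref{thm:Main3} stops at $X/\log X$. For an integral point, we do not know how to rule out that $B_p$ is a perfect power for infinitely many primes $p$.

\end{document}
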